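\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title[Motivic integration without a base field]{Motivic integration over Deligne-Mumford stacks without a base field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\AA{\mathbb A}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\LL}{\mathbb L}
\newcommand{\bW}{\mathbf W}
\newcommand{\bA}{\mathbf A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
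\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\hM}{\hat{\mathcal M}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Jac}{\mathrm{Jac}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sht}{sht}
\DeclareMathOperator{\lct}{lct}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We construct motivic integration over Deligne-Mumford stacks of finite type over a complete local ring with perfect residue field, using arcs whose discrete valuation ring is allowed to vary. We prove the transformation rule for all proper birational morphisms, with no tameness, smoothness or flatness assumption, and apply it to birational geometry in mixed characteristic.
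\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper extends the transformation rule of motivic integration to Deligne-Mumford stacks which are not defined over a field. For varieties the rule is due to Kontsevich and to Denef and Loeser \cite{DL}.

Let us recall its known forms for stacks. Let $f:\cY\to\cX$ be a tame proper birational morphism of Deligne-Mumford stacks over a perfect field $k$, where $\cY$ is smooth and $\cX$ is smooth or a variety. Yasuda \cite{Y06} defined measures on the spaces of twisted arcs and proved
\[
\int F\,\LL^{\fs_\cX}d\mu_\cX=\int (F\circ f_\infty)\,\LL^{-\ord\Jac_f+\fs_\cY}d\mu_\cY ,
\]
where the shift functions $\fs_\cX,\fs_\cY$ account for the stabilizers. He later removed tameness and smoothness, working over $k$ or $k[[t]]$ \cite{Y19}. Satriano and Usatine obtained versions for Artin stacks \cite{SU1,SU2,SU3}. Zhang \cite{Zh} lifted the rule for smooth varieties to $K$-theory spectra and also treated relative jets over a Noetherian base. In mixed characteristic there are the theories of Sebag and Loeser \cite{Seb,LS} and a point-counting wild McKay correspondence \cite{Y17}.

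These theories are relative to a base. In mixed characteristic this is a serious restriction. Consider the regular scheme $X=\Spec\ZZ_p[x,y]/(xy-p)$. No point of $X$ with values in an unramified extension of $\ZZ_p$ passes through the node of the special fiber. In general, integration relative to $\ZZ_p$ sees only the smooth locus of a regular model. In equal characteristic one avoids this by regarding the total space as a variety over the residue field. For $\ZZ_p$ there is no such field.

Our remedy is to make the valuation ring a part of the arc. Let $\Lambda$ be a complete Noetherian local ring with perfect residue field $k$, and let $X$ be of finite type over $\Lambda$. An \emph{absolute arc} of $X$ consists of a complete discrete valuation ring $\cO$, a uniformizer $t$, and a morphism $\Spec\cO\to X$ centered in the special fiber $X_k$. Along such an arc $p$ has an expansion $\sum_{j\ge1}[c_j]t^j$, like any other local coordinate. We define a motivic measure on these arcs. If $X$ is regular, the total measure is the class $\{X_k\}$ of the whole special fiber, however singular it is. We also define twisted arcs of a stack, their measure, a shift function, and a Jacobian order $\fj_f$, which equals $\ord\Jac_f$ when the source is regular.

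\begin{thm}\label{thm-intro}
Let $f:\cY\to\cX$ be a proper birational morphism of reduced Deligne-Mumford stacks of finite type and pure dimension over $\Lambda$. Then for every measurable function $F$,
\[
\int F\,\LL^{\fs_\cX}d\mu_\cX=\int (F\circ f_\infty)\,\LL^{-\fj_f+\fs_\cY}d\mu_\cY .
\]
(Theorem \ref{thm-main} is the detailed statement.)
\end{thm}

Both stacks may be singular and wild, may have nontrivial generic stabilizers, and need not be flat over $\Lambda$. No resolution of singularities is used.

\begin{rem}
The integrals lie in the completed Grothendieck ring $\hM_k$ of $k$-varieties modulo universal homeomorphisms. The further relation $\{\AA^n/G\}=\LL^n$ of \cite{Y19} is not needed. On the other hand, we do not claim the formula in the finer semiring of \cite{Y06}. Our measure and shift function are normalized differently from those of \cite{Y06}, and the two differences cancel (see the proof of Proposition \ref{prop-tame}).
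\end{rem}

We turn to applications. As in \cite{Y06}, integration attaches an invariant $\Sigma_W(\cX,D)$ to a normal stack $\cX$, a $\QQ$-divisor $D$ with $K_\cX+D$ $\QQ$-Cartier, and a constructible subset $W$ of the special fiber. It is preserved by crepant birational maps (Theorem \ref{thm-pairs}). For regular tame stacks we can compute it, and then the assumptions on the base ring can be removed. For a tame stack $\cZ$ over a field, let $\{\cZ\}_{orb}$ be the class of its cyclotomic inertia stack weighted by the shift number (Definition \ref{def-orb}). For a scheme this is the usual class.

\begin{thm}\label{thm-K}
Let $S$ be any regular Noetherian scheme. Let $\cX$ and $\cX'$ be $K$-equivalent regular tame Deligne-Mumford stacks of finite type over $S$. For every point $s\in S$, if $k$ is the perfect closure of its residue field, then
\[
\{\cX\times_S\Spec k\}_{orb}=\{\cX'\times_S\Spec k\}_{orb}\quad\text{in }\hM_k .
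\]
\end{thm}

To our knowledge this is new even for schemes. Relative integration, as in \cite{Ba,LS}, compares only the loci which are smooth over the base. The next statement includes the Euler factors at the primes of bad reduction.

\begin{cor}\label{cor-zeta}
$K$-equivalent regular schemes of finite type over $\ZZ$ have the same zeta function. This applies to any two birational regular integral projective $\ZZ$-schemes with relatively nef canonical sheaves.
\end{cor}

In the wild case we obtain a McKay correspondence over a regular base of any dimension and characteristic. Here $v$ is the colength of the tuning module, as in \cite{Y17,Y19}.

\begin{cor}\label{cor-mckay}
Suppose that $\Lambda$ is regular and that a finite group $G\subset\GL_n(\Lambda)$ acts on $\AA^n_\Lambda$ freely in codimension one. Put $\cB=[\Spec\Lambda/G]$. Then
\[
\Sigma(\AA^n_\Lambda/G,0)=\int_{|\cJ_\infty\cB|}\LL^{n-v+\fs_\cB}\,d\mu_\cB .
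\]
\end{cor}

Finally, Musta\c{t}\u{a}'s formula \cite{Mu}, proved in positive characteristic by Zhu \cite{Zhu}, extends to mixed characteristic.

\begin{cor}\label{cor-lct}
Suppose that $\Lambda$ is regular of dimension $d$, and let $\fa$ be a nonzero proper ideal. Its log canonical threshold at the closed point is given in terms of absolute jets by
\[
\lct(\fa)=d-\sup_{n\ge0}\frac{\dim J_n\Spec(\Lambda/\fa)}{n+1}.
\]
\end{cor}

Several ingredients come from earlier work. For $X=\Spec\ZZ_p$ our measure is a motivic form of the measure on Eisenstein polynomials in Serre's mass formula \cite{Ser}, and the jets are truncated valuation rings as studied by Deligne \cite{De}. For schemes we follow the method of \cite{DL}, with the conormal module of the graph of an arc in place of the pull-back of differentials, and we use N\'eron's dilatations \cite{BLR}. For stacks we regard twisted arcs as ordinary arcs of a moduli space of covers. This idea is the untwisting of \cite{Y19}, in a form close to the warping of \cite{SU1}.

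\subsection{Notation and convention}

We fix $\Lambda$, $k$ and an algebraically closed field $\kappa\supset k$ of cardinality greater than $\max(\sharp k,\aleph_0)$. Schemes and Deligne-Mumford (DM) stacks are separated and, unless otherwise stated, of finite type over $\Lambda$. Products are taken over $\Lambda$. The \emph{dimension} of an integral scheme is the dimension of the closure of its image in $\Spec\Lambda$ plus the transcendence degree of the corresponding field extension. A \emph{variety} is a reduced \emph{affine} scheme of pure dimension. DM stacks over which we integrate are reduced and of pure dimension.

\begin{itemize}
\item $p$: the characteristic of $k$
\item $\bW(\cdot)$: the Witt vectors if $p>0$, the field itself if $p=0$
\item $\bW:=\bW(\kappa)$, and $[c]\in\bW$: the Teichm\"uller lift of $c\in\kappa$
\item $P=\bW(k)[[z]]$: a power series ring in finitely many variables, with a fixed surjection onto $\Lambda$
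\item $\cO$, $t$, $K$: a disc, its uniformizer and its fraction field
\item $\cO_n:=\cO/t^{n+1}$
\item $\ord$: the valuation of any finite extension of $K$, with $\ord t=1$
\item $\pi_n$, $\pi$: the $n$-jet and the center of an arc
\item $\Mat_m$: the affine space of $m\times m$ matrices
\end{itemize}

\section{Absolute jets and twisted arcs}

\subsection{Short review of definable sets}

A subset of $\kappa^m$ is \emph{definable} if it is the set of $\kappa$-points of a constructible subset of $\AA^m_k$. A map is definable if its graph is. We use three standard facts on algebraically closed fields \cite{Ma}. First-order conditions with parameters in $k$ give definable sets. The quotient of a definable set by a definable equivalence relation is definable. Finally, a family of definable conditions in countably many variables, with countably many additional parameters allowed, has a solution if every finite subfamily has one. We call the last fact \emph{compactness}.

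\begin{lem}\label{lem-affine}
Let $B\to S$ be a definable map whose fibers carry a uniformly definable structure of $e$-dimensional affine space over $\kappa$. Then there is a definable bijection $B\cong S\times\kappa^e$ over $S$.
\end{lem}

\begin{proof}
Let $k_s$ be the perfect closure of $k(s)$, for $s\in S$. The affine frames of the fiber over $s$ form a torsor under the affine group, definable over $k_s$. It has a point over $\bar k_s$, hence one over $k_s$ by Hilbert's Theorem 90. This point is the value at $s$ of a definable function. By compactness finitely many such functions provide a frame for every fiber.
\end{proof}

\subsection{Jets of affine schemes}

\begin{defn}
A \emph{disc} is a quotient $\cO$ of $\bW[[t]]$ which is a discrete valuation ring with uniformizer $t$. An \emph{(absolute) arc} of $X=\Spec R$ is a disc $\cO$ with a $\bW(k)$-morphism $\gamma:\Spec\cO\to X$ sending the closed point into $X_k$. An \emph{$n$-jet} is defined in the same way, with the quotient $\cO_n$ of $\bW[[t]]$ in place of $\cO$. We write $J_\infty X$ and $J_nX$ for the sets of arcs and $n$-jets.
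\end{defn}

Put $R':=R\otimes_P\bW[[z,t]]$. An arc $\gamma$ gives a surjection $R'\to\cO$ and is determined by its kernel $I_\gamma$. Its $n$-jet corresponds to $I_\gamma+t^{n+1}R'$. A flat local homomorphism of Noetherian rings with complete source and geometrically regular closed fiber is regular \cite{An}. This applies to $P\to\bW[[z,t]]$, because $k$ is perfect. Hence $R\to R'$ is regular.

Embed $X$ in $\bA=\Spec P[x_1,\dots,x_b]$ and put $\nu=\dim P+b$. For $a\in\kappa^b$ let $u_1,\dots,u_\nu$ be the list consisting of $p$ (if $p>0$), the $z_i$ and the $x_j-[a_j]$. Each element of a disc has a unique expansion $\sum[c_j]t^j$. Therefore the arcs of $\bA$ centered at $a$ correspond bijectively to families of \emph{digits} $c_{ij}\in\kappa$, the ideal of the arc being generated by
\begin{equation}\label{eq-digits}
y_i=u_i-\sum_{j\ge1}[c_{ij}]t^j\qquad(1\le i\le\nu).
\end{equation}
Thus $J_n\bA=\kappa^{b+n\nu}$, and $J_\infty X=\varprojlim J_nX$. In the same way, arcs through a regular point of $X$ are described by the digits of any regular system of parameters of $R'/t$ at this point.

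Modulo a power of $(u,t)$, an element of $P[x]$ has a finite Taylor expansion. Its coefficients are truncated Witt vectors depending definably on $a$, and the operations on such vectors are polynomial. So $J_nX\subset J_n\bA$ is definable, and morphisms induce definable maps of jets. In particular the definable structure does not depend on the embedding. For the same reason, the finite length modules that we build from jets, their homomorphisms and their lengths are described by first-order formulas.

\subsection{Conormal modules}

For an arc $\gamma$ of a variety $X$ of dimension $d$, put
\[
C_\gamma:=I_\gamma/I_\gamma^2,\qquad \bar C_\gamma:=C_\gamma/\text{torsion},\qquad T_\gamma:=\Hom_\cO(C_\gamma,\cO).
\]
If $\Lambda=k$, then $C_\gamma=\gamma^*\Omega_{X/k}$. We call $\gamma$ \emph{nondegenerate} if its generic point lies in the regular locus of $X$. Then the localization of $R'$ at $I_\gamma$ is regular of dimension $d$, so $C_\gamma$ has rank $d$. If $X$ is regular at the center, $C_\gamma$ is free.

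\begin{lem}\label{lem-conormal}
Let $f:Y\to X$ be a morphism and $\gamma\in J_\infty Y$.
\begin{enumerate}
\item There is a natural exact sequence $C_{f\gamma}\to C_\gamma\to\gamma^*\Omega_{Y/X}\to0$. The first map is injective if $f$ is smooth along $\gamma$. It is injective after $\otimes K$ if $f$ is smooth at the generic point of $\gamma$.
\item The module $C_\gamma/t^{n+1}$ depends only on $\pi_n\gamma$, functorially.
\item Let $\cO\subset\cE$ be a finite extension of discrete valuation rings. Regard $\cE$ as a disc by means of a uniformizer $s$, and let $\beta$ be the induced arc over $\cE$. Then $C_\beta\cong C_\gamma\otimes_\cO\cE$, compatibly with (1).
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is the Jacobi-Zariski sequence. For (2), the ideal $I=I_\gamma+(t^{n+1})$ satisfies $I/(I^2+(t^{n+1}))=C_\gamma/t^{n+1}$. For (3), write $t=h(s)=\sum_{j\ge l}[h_j]s^j$ in $\cE$, where $l$ is the degree. The map $\bW[[t]]\to\bW[[s]]$, $t\mapsto h(s)$, is finite free of rank $l$. The surjection $\cO\otimes_{\bW[[t]]}\bW[[s]]\to\cE$ is an isomorphism, since both sides are free of rank $l$ over $\cO$. So (3) is flat base change.
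\end{proof}

Suppose that $\pi_n\gamma'=\pi_n\gamma$. For $y\in I_\gamma$, the element $\gamma'(y)$ is divisible by $t^{n+1}$. The two discs may differ, but they agree modulo $t^{n+1}$. We obtain a linear map
\[
\delta_n(\gamma,\gamma'):C_\gamma\to\cO_n,\qquad y\mapsto t^{-n-1}\gamma'(y),
\]
which is compatible with morphisms of schemes. If $c_{ij}$ and $c'_{ij}$ are the digits of the two arcs, then
\begin{equation}\label{eq-delta}
\delta_n(\gamma,\gamma')(y_i)=\sum_{j>n}([c'_{ij}]-[c_{ij}])\,t^{j-n-1}.
\end{equation}
This has two consequences. For $m\le n+1$, the jet $\pi_{n+m}\gamma'$ and the map $\delta_n(\gamma,\gamma')$ modulo $t^m$ determine each other. Moreover, if $\gamma',\gamma''$ have the same $(n+m-1)$-jet, then the difference of their next digits is the coefficient of $t^{m-1}$ in $\delta_n(\gamma,\gamma'')-\delta_n(\gamma,\gamma')$.

\subsection{Twisted arcs and frames}

\begin{defn}
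A \emph{twisted arc} of a DM stack $\cX$ is a disc $\cO$ with an object $\xi\in\cX(K)$ over $\bW(k)$ having the following property. For some finite extension $L/K$, the object $\xi_L$ extends to a morphism $\Spec\cO_L\to\cX$ sending the closed point into $\cX_k$. The image of the closed point is the \emph{center}. We write $|\cJ_\infty\cX|$ for the set of isomorphism classes. A morphism $f$ induces the map $f_\infty:(\cO,\xi)\mapsto(\cO,f\xi)$.
\end{defn}

A \emph{chart} of $\cX$ consists of a variety $V$ with an action of a finite group $G$, a representable \'etale morphism $[V/G]\to\cX$, and a $G$-stable definable set $\Theta\subset V_k(\kappa)$ such that $[\Theta/G]\to\cX_k(\kappa)$ is fully faithful.

\begin{lem}\label{lem-chart}
There are finitely many charts whose images partition $\cX_k(\kappa)$. For each chart, the groupoid of twisted arcs of $[V/G]$ centered in $[\Theta/G]$ is equivalent to that of twisted arcs of $\cX$ centered in its image.
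\end{lem}

\begin{proof}
The construction is standard (see \cite[\S6]{LMB}, \cite{Ry}). Take an \'etale surjection $U\to\cX$ with $U$ affine. Let $V$ be the complement of the diagonals in the $n$-fold fiber power of $U$ over $\cX$. It is affine, because $\cX$ has finite diagonal and the diagonals are open and closed. A geometric fiber of $[V/S_n]\to\cX$ is the set of $n$-element subsets of the fiber of $U$. Let $\Theta$ be the locus where the latter has exactly $n$ elements, and let $n$ vary.

For the second assertion, pull back $[V/G]$ to $\Spec\cO_L$, with $L/K$ normal. Exactly one point of the closed fiber comes from $\Theta$, and it extends to a unique section. By uniqueness, the generic point of this section descends to $K$.
\end{proof}

Fix a chart and put $N=\sharp G$. A twisted arc in the chart is a $G$-torsor over $K$ with an equivariant morphism $\Spec\cA\to V$, where $\cA$ is the integral closure of $\cO$ in the torsor. Let $\cE$ be a local factor of $\cA$, let $H\subset G$ be its stabilizer, and put $l=\sharp H$. The fraction field $L$ of $\cE$ is the smallest extension over which $\xi$ extends, and $H$ is its Galois group. We get a representable morphism $[\Spec\cE/H]\to\cX$, as in \cite{Y06,Y19}. A choice of $\cE$ and of a uniformizer $s$ of $\cE$ gives an arc of $V$, which we call a \emph{branch}.

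A \emph{frame} of the twisted arc is an $\cO$-basis $e_1,\dots,e_N$ of $\cA$. Let $M^{+}$ be the affine scheme whose points over a $\Lambda$-algebra $R$ are the commutative $R$-algebra structures on $R^N$, with a $G$-action and an equivariant $\Lambda$-homomorphism $\Gamma(V)\to R^N$. The open subscheme where the algebra is a $G$-torsor is
\[
M^\circ=(V\times\GL_N)/G,
\]
the coordinates of $\GL_N$ being $x_{g,i}=g(e_i)$. It is a $\GL_N$-torsor over $[V/G]$. The form $\omega=\det(x)^{-N}\bigwedge dx_{g,i}$ descends to a generator of $\det\Omega_{M^\circ/[V/G]}$.

The \emph{frame variety} $M$ is the reduced closure of $M^\circ$ in $M^+$. Invariant functions on $V$ map to scalar multiples of $1$ over $M^\circ$, hence over $M$. This gives a morphism $M\to Q:=V/G$. It is generically smooth, because $V\to Q$ is generically \'etale.

Framed twisted arcs in the chart are the arcs of $M$ such that the generic point lies in $M^\circ$, the algebra $\cA$ is normal, and its closed points map into $\Theta$. The last two conditions are definable conditions on the $1$-jet, since normality means that each local factor of $\cA/t^2$ has principal maximal ideal.

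\section{Motivic integration}

\subsection{The ring of values}

The Grothendieck ring of definable sets is that of $k$-varieties modulo universal homeomorphisms. Let $\LL=\{\kappa\}$ and adjoin $\LL^{\pm1/r}$, with $r$ sufficiently divisible. Filter this ring by giving $\{S\}\LL^a$ dimension $\dim S+a$. We write $\hM_k$ for the completion, and $\dim$ for the filtration degree. The class $\{\GL_N\}$ is invertible in $\hM_k$.

A DM stack of finite type over $k$ has a class in $\hM_k$ \cite{Ek}. This class is additive over stratifications, and a $\GL_N$-torsor over $\cV$ has class $\{\cV\}\{\GL_N\}$.

\subsection{Cylinders and motivic measure}

Let $X=\Spec R$ be a variety of dimension $d$. A \emph{cylinder} is the preimage in $J_\infty X$ of a definable subset of some $J_nX$. It is \emph{stable} if all its arcs are nondegenerate. The nondegenerate arcs form an increasing countable union of stable cylinders, obtained by bounding the order of the ideal of the singular locus.

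\begin{prop}\label{prop-hensel}
For a stable cylinder $A$ there is an integer $c$ such that the following hold for all $n>c$ and $\gamma\in A$.
\begin{enumerate}
\item The set $\pi_nA$ is definable and $A=\pi_n^{-1}\pi_nA$.
\item The torsion of $C_\gamma$ is killed by $t^c$.
\item For $1\le m\le n+1-c$, the map $\delta_n(\gamma,\cdot)$ identifies the fiber of $\pi_{n+m}A\to\pi_nA$ over $\pi_n\gamma$ with $T_\gamma/t^m$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $I_X$ be the ideal of $X$ in $\bA$ and put $\rho=\nu-d$. Choose finitely many systems $(h;g_1,\dots,g_\rho)$ in $P[x]$, with $g_i\in I_X$ and $hI_X\subset(g_1,\dots,g_\rho)$, such that the sets $h\ne0$ cover the regular locus of $X$.

Call a $c$-jet of $X$ \emph{good} if, for one of these systems, $h\neq0$ in $\cO_c$ and the classes of the $g_i$ have $\rho$ nonzero elementary divisors in the conormal module $\cO_c^\nu$ of the jet in $\bA$ (Lemma \ref{lem-conormal}(2)). This condition is definable and passes to extensions of the jet. The $c$-jet of a nondegenerate arc is good for large $c$, because the $g_i$ are part of a regular system of parameters of $P[x]'$ at the ideal of the arc. By compactness there is $c$ such that $A$ is the preimage of a definable set $S$ of good $c$-jets.

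Let $n>c$ and take an $(n+c)$-jet of $X$ over $S$. Extend it to an arc $\alpha$ of $\bA$, with ideal $(y_1,\dots,y_\nu)$. By the theory of elementary divisors, after invertible $\bW[[t]]$-linear changes of the $g_i$ and of the $y_i$, we have
\[
g_i\equiv t^{c_i}y_i \mod (y)^2+(t^{n+c+1}),\qquad c_i\le c .
\]
Adjoin $Y_i=y_i/t^n$ to $P[x]'$ and complete at $(t,Y)$. The result $D$ is a regular local ring with parameters $t,Y_1,\dots,Y_\nu$. In it, $g_i=t^{n+c_i}(Y_i+t\epsilon_i)$ for some $\epsilon_i\in D$. For any $a_{\rho+1},\dots,a_\nu\in\bW[[t]]$, the quotient
\[
D/(Y_i+t\epsilon_i\ (i\le\rho),\ Y_i-ta_i\ (i>\rho))
\]
is a disc. It defines an arc $\gamma'$ of $\bA$ with $\pi_n\gamma'=\pi_n\alpha$. The $g_i$ vanish on $\gamma'$ and $h$ does not, so $\gamma'$ is an arc of $X$. Thus $\pi_nA$ is the image of the set of $(n+c)$-jets over $S$. This proves (1).

Now take $\alpha=\gamma\in A$. The module $C_\gamma$ has rank $d$, and $t^{c_i}y_i=0$ in it for $i\le\rho$. Hence $y_1,\dots,y_\rho$ generate its torsion, and the other $y_i$ form a basis of $\bar C_\gamma$. This proves (2). By (2), every $\delta_n(\gamma,\gamma')$ kills the torsion modulo $t^{n+1-c}$. Conversely, the arc constructed above has $\delta_n(\gamma,\gamma')(y_i)=a_i$ for $i>\rho$, and the $a_i$ are arbitrary. This proves (3).
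\end{proof}

By (3) and \eqref{eq-delta}, each fiber of $\pi_{n+1}A\to\pi_nA$ is a $d$-dimensional affine subspace in the last digits. By Lemma \ref{lem-affine},
\[
\mu_X(A):=\{\pi_nA\}\LL^{-nd},\qquad \dim A:=\dim\pi_nA-nd
\]
are independent of $n\gg0$. For regular $X$, the description by digits gives $\mu_X(J_\infty X)=\{X_k\}$.

\subsection{Integrals of measurable functions}

\begin{defn}
A set of arcs is \emph{negligible} if it is contained in $J_\infty Z$ for a nowhere dense closed $Z\subset X$. A function $F:A\to\hM_k$ on a set of arcs is \emph{measurable} if, for some such $Z$, the set $A\setminus J_\infty Z$ is a countable disjoint union of stable cylinders $A_i$ on which $F$ is constant. We then put
\[
\int_AF\,d\mu_X:=\sum_iF(A_i)\mu_X(A_i)
\]
if $\dim F(A_i)+\dim A_i\to-\infty$, and define the integral to be $\infty$ otherwise. A set is measurable if the constant function on it is. Measurability of $\QQ$-valued functions is defined in the same way.
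\end{defn}

The integral is well defined by the next lemma.

\begin{lem}\label{lem-negligible}
Let $A$ be a stable cylinder and $h\in R$ a nonzerodivisor. Put $A_m=\{\gamma\in A\mid\ord\gamma(h)\ge m\}$. Then $\dim A_m\to-\infty$.
\end{lem}

\begin{proof}
Let $c$ be as in Proposition \ref{prop-hensel}, $n>c$ and $\gamma\in A$. Consider $D=R'[I_\gamma/t^{n+1}]\subset R'[1/t]$. Let $y_1,\dots,y_d\in I_\gamma$ lift a basis of $\bar C_\gamma$ and put $Y_i=y_i/t^{n+1}$. If $w\in I_\gamma$ is torsion in $C_\gamma$, then $t^cw\in I_\gamma^2$, so $w/t^{n+1}\in tD$. Hence $D/tD$ is a quotient of $\kappa[Y_1,\dots,Y_d]$. Each arc $\gamma'$ with $\pi_n\gamma'=\pi_n\gamma$ extends to $D$, and the residues of the $\gamma'(Y_i)$ are affine coordinates of $\pi_{n+1}\gamma'$. All values occur, so $D/tD=\kappa[Y]$.

Since $h$ is a nonzerodivisor of $D$, Krull's intersection theorem gives $h=t^ah_0$ with $h_0\notin tD$. Thus the $(n+1)$-jets of arcs of $A_\infty:=\bigcap A_m$ lie in a hypersurface of the fiber over $\pi_n\gamma$. The set $A_\infty$ is invariant under $\mathrm{Aut}(\kappa/k)$. So for $\gamma\in A_\infty$, the jet $\pi_{n+1}\gamma$ is not generic in this fiber over $k(\pi_n\gamma)$. Therefore $k(\pi_n\gamma)$ has transcendence degree at most $(d-1)n+c'$ over $k$, with $c'$ independent of $\gamma$ and $n$.

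By compactness $\bigcap_m\pi_nA_m=\pi_nA_\infty$. The definable sets $\pi_nA_m$ decrease with $m$, so $\dim\pi_nA_m\le(d-1)n+c'$ for $m\gg0$, again by compactness. For such $m$ we get $\dim A_m\le c'-n$.
\end{proof}

Suppose that $A\setminus A_\infty$ is a disjoint union of stable cylinders $B_j$. By compactness each $A\setminus A_m$ meets only finitely many $B_j$. The lemma then gives $\dim B_j\to-\infty$, $\max\dim B_j=\dim A$ and $\sum\mu_X(B_j)=\mu_X(A)$. Passing to common refinements, we see that the integral does not depend on any choice and ignores negligible sets. From now on, functions need only be defined outside negligible sets.

\subsection{Jacobian orders}

Let $f:Y\to X$ be a morphism of varieties which is smooth on a dense open set. For $\gamma\in J_\infty Y$ outside a negligible set, Lemma \ref{lem-conormal} gives an exact sequence
\[
0\to C_{f\gamma}\otimes K\to C_\gamma\otimes K\to\gamma^*\Omega_{Y/X}\otimes K\to0 .
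\]
Let $\theta$ generate $\det\bar C_{f\gamma}$ and let $0\ne\eta\in\det(\gamma^*\Omega_{Y/X}\otimes K)$. We define $\fj_{Y/X}(\eta)$ to be the order of $\theta\wedge\eta$ with respect to the lattice $\det\bar C_\gamma$. If $f$ is generically \'etale, we take $\eta=1$ and write $\fj_f$ or $\fj_{Y/X}$. This is the length of the cokernel of $T_\gamma\to T_{f\gamma}$. If $Y$ is moreover regular, it is the length of $\gamma^*\Omega_{Y/X}$, that is, $\ord\Jac_f$. If $f$ is smooth, then $\fj_{Y/X}(\eta)=\ord\eta$. For $Z\to Y\to X$ we have the chain rule
\begin{equation}\label{eq-chain}
\fj_{Z/X}(\eta\wedge\eta')=\fj_{Y/X}(\eta)+\fj_{Z/Y}(\eta').
\end{equation}

We also evaluate these orders on points with values in a finite extension $\cE$ of $\cO$. We then regard $\cE$ as a disc, but keep the normalization $\ord t=1$. By Lemma \ref{lem-conormal}(3), the result does not depend on the uniformizer of $\cE$ and is unchanged when $\cE$ is enlarged.

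The function $\fj_f$ is measurable. Indeed, on a stable cylinder, $\bar C_\gamma/t^m$ is the quotient of $C_\gamma/t^{m+c}$ by the kernel of $t^c$, so Lemma \ref{lem-conormal}(2) shows that the level sets of $\fj_f$ are cylinders. For a rational form $\eta$, the function $\fj_{Y/X}(\eta)$ is measurable too. On each component we may write $\eta=a\,dy_1\wedge\dots\wedge dy_m$ with regular functions $y_i$, and then $\fj_{Y/X}(\eta)=\ord a+\fj_{(f,y)}$.

\begin{prop}\label{prop-scheme}
Let $f:Y\to X$ be a generically \'etale morphism of varieties, and let $B\subset J_\infty Y$ be a set on which $f_\infty$ is injective.
\begin{enumerate}
\item Suppose that $B$ is a stable cylinder, that the generic points of its arcs lie in the \'etale locus of $f$, and that $\fj_f=e$ on $B$. Then $f_\infty B$ is a stable cylinder, and $\pi_nB\cong\pi_nf_\infty B\times\kappa^e$ definably for $n\gg0$.
\item Suppose that $B$ is measurable. A function $F$ on $f_\infty B$ is measurable if and only if $F\circ f_\infty$ is, and then
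\[
\int_{f_\infty B}F\,d\mu_X=\int_B(F\circ f_\infty)\LL^{-\fj_f}d\mu_Y .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Images and preimages of negligible sets are negligible, so (2) follows from (1). In (1), the arcs of $f_\infty B$ are nondegenerate, so they lie in one stable cylinder by compactness. Choose $c$ as in Proposition \ref{prop-hensel} for this cylinder and for $B$, and let $n>2e+c$.

Let $\gamma\in B$, and let $\alpha\in J_\infty X$ satisfy $\pi_n\alpha=\pi_nf\gamma$. Modulo $t^{e+1}$, the element $\delta_{n-e}(f\gamma,\alpha)$ lies in $t^eT_{f\gamma}$, which is contained in the image of $T_\gamma$. Hence there is $\gamma_1\in B$ with $\pi_{n-e}\gamma_1=\pi_{n-e}\gamma$ and $\pi_{n+1}f\gamma_1=\pi_{n+1}\alpha$. Repeating this and passing to the limit, we find $\gamma'\in B$ with $f\gamma'=\alpha$ and $\pi_{n-e}\gamma'=\pi_{n-e}\gamma$. So $f_\infty B$ is the preimage of the definable set $f_n\pi_nB$.

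By injectivity, it also follows that all points of the fiber of $\pi_nB\to\pi_nf_\infty B$ through $\pi_n\gamma$ lie over $\pi_{n-e}\gamma$. Thus $\delta_{n-e}$ identifies this fiber with the kernel of $T_\gamma/t^e\to T_{f\gamma}/t^e$, a module of length $e$. By \eqref{eq-delta}, the successive truncations of the fiber form a tower of affine spaces whose dimensions add up to $e$. Partition the base according to these dimensions and apply Lemma \ref{lem-affine}.
\end{proof}

\subsection{Integration over stacks and the shift function}

Let $\cX$ be a DM stack of dimension $d$, and choose charts as in Lemma \ref{lem-chart}. A function $F$ on $A\subset|\cJ_\infty\cX|$ is \emph{measurable} if, for each chart, its pull-back to the set $\tilde A\subset J_\infty M$ of framed arcs over $A$ is measurable. Negligible sets are defined in the same way. We put
\[
\int_AF\,d\mu_\cX:=\sum_{\text{charts}}\frac1{\{\GL_N\}}\int_{\tilde A}F\,d\mu_M .
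\]
If $\tilde A$ is stable, its contribution to $\mu_\cX(A)$ is
\[
\frac{\{\pi_n\tilde A\}}{\{\GL_N\}\LL^{nN^2}}\,\LL^{-nd}.
\]
The denominator is the class of the group $\GL_N(\cO_n)$ of changes of frame. So we are counting twisted $n$-jets with their automorphisms. Independence of the charts will follow from Theorem \ref{thm-main}.

The number $l$ and the $n$-jets of the branches can be read definably from the $n$-jet of a framed arc, for $n\ge1$. Hence a measurable function on $J_\infty V$, evaluated on a branch and divided by $l$, gives a measurable function of twisted arcs whenever it is independent of the branch. This applies to $\fj_{V/Q}$.

It also applies to the Jacobian order $\fj_f$ of a birational morphism $f:\cY\to\cX$. We define this by lifting $\Spec\cE\to\cY$ to a morphism of affine \'etale atlases. By \eqref{eq-chain} it is independent of the lift. It is measurable because jets lift uniquely along \'etale morphisms once their centers are lifted.

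We now define the shift function. For a finite $\cE$-module $C$ with a semilinear $H$-action, put
\[
v(C):=\ord\det\bigl(\Hom^H_\cE(C,\cE)\otimes_\cO\cE\to\Hom_\cE(C,\cE)\bigr).
\]
The map becomes bijective over $L$ by Galois descent. Let $\fd$ be the order of the different of $\cE/\cO$. For a free module of rank one over the skew group ring, the determinant is a square root of the discriminant, so $v=l\fd/2$.

\begin{defn}
Given a twisted arc in a chart, choose variables $x_1,\dots,x_m$ permuted freely by $H$, and extend $\Gamma(V)'\to\cE$ to an equivariant surjection $\Gamma(V)'[x_1,\dots,x_m]\to\cE$. Let $C$ be its conormal module. The \emph{shift function} is
\[
\fs_\cX:=\Bigl(1+\frac m2\Bigr)\fd-v(C).
\]
\end{defn}

Adding an orbit of variables extends $C$ by a free module of rank one over the skew group ring. The extension splits, so $\fs_\cX$ does not change. Taking the union of two sets of variables, we see that $\fs_\cX$ is independent of them. It is also independent of the chart. For two charts $V_1,V_2$, the scheme $V_1\times_\cX V_2$ gives a third chart with the same $\cE$ and $H$, and it is equivariantly \'etale over both. If $H$ is trivial, then $\fs_\cX=0$.

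\subsection{Transformation rule}

Let $f:\cY\to\cX$ be a birational morphism. Choose a dense open $\cU\subset\cX$ with dense preimage, over which $f$ is an isomorphism. Then $f_\infty$ is injective on twisted arcs whose generic point lies over $\cU$. If $f$ is proper, the valuative criterion \cite[\S7]{LMB} shows that $f_\infty$ is bijective outside negligible sets.

\begin{thm}[Transformation rule]\label{thm-main}
Let $f:\cY\to\cX$ be a birational morphism of DM stacks, each equipped with any system of charts. Let $A\subset|\cJ_\infty\cX|$ be contained in the image of $f_\infty$ up to a negligible set; this is automatic if $f$ is proper. A function $F:A\to\hM_k$ is measurable if and only if $F\circ f_\infty$ is. In this case
\[
\int_AF\,\LL^{\fs_\cX}d\mu_\cX=\int_{f_\infty^{-1}(A)}(F\circ f_\infty)\,\LL^{-\fj_f+\fs_\cY}d\mu_\cY
\]
in $\hM_k\cup\{\infty\}$. In particular, taking $f=\mathrm{id}$, the measure $\mu_\cX$ is independent of the charts.
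\end{thm}

\begin{proof}
Fix a chart $[V_1/G_1]$ of $\cY$ and a chart $[V_2/G_2]$ of $\cX$, with associated objects $N_i,M_i,Q_i,\omega_i$. Put $\fs_1=\fs_\cY$ and $\fs_2=\fs_\cX$. Let $B$ be the set of twisted arcs of $\cY$ which lie generically over $\cU$, belong to the first chart, and have image in the second. We identify $B$ with its image. It suffices to show that $B$ is measurable on both sides and to prove the theorem for $A\subset B$. We compare both sides with an integral over arcs carrying two frames.

\emph{Step 1: a common variety.}
Put $V=V_1\times_\cX V_2$ and $Q=V/(G_1\times G_2)$. The variety $V$ is \'etale over $V_1$ and finite over $V_1\times V_2$. Restrict the $M_i^\circ$ to $\cU$ and put
\[
Z^\circ=M_1^\circ\times_\cU M_2^\circ,\qquad M_1^\sharp=M_1^\circ\times_\cX[V_2/G_2].
\]
The scheme $M_1^\sharp$ is \'etale over $M_1$. It carries a finite \'etale algebra of rank $N_2$, coming from $V_2$, and $Z^\circ$ is the bundle of its frames $(e_j)$.

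Choose rational sections $b_1,\dots,b_{N_2}$ of this algebra which form a basis at all generic points. After multiplying them by a nonzerodivisor of $\Gamma(M_1)$, we may assume that they are integral over $\Gamma(M_1)$. The matrix $\tau_1=(\mathrm{Tr}(b_ie_j))$ trivializes $Z^\circ\to M_1^\sharp$ over a dense open set. Define $\tau_2$ in the same way with the two charts exchanged.

Let $Z^1\subset Z^\circ$ be a dense affine open set on which $\tau_1$ and $\tau_2$ are defined. The morphism
\[
Z^1\to M_1\times M_2\times Q\times\Mat_{N_2}\times\Mat_{N_1}
\]
is quasi-finite. By Zariski's main theorem, $Z^1$ is a dense open subset of a variety $Z$ which is finite over this product.

Let $\hat B$ be the set of arcs of $Z$ with generic point in $Z^1$ whose images in $M_1$ and $M_2$ are framed twisted arcs in the charts. It is measurable. Such an arc gives an element of $B$ with frames of its two algebras $\cA_1$ and $\cA_2$. Conversely, these data give a $K$-point of $Z^\circ$. Suppose that it lies in $Z^1$. Its images in $M_1$ and $M_2$ are integral. So is its image in $Q$, since $V$ is finite over $V_1\times V_2$. So are $\tau_1$ and $\tau_2$, whose entries are traces of integral elements. Hence the point extends to an arc in $\hat B$.

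\emph{Step 2: forgetting a frame.}
The morphism $g:Z\to M_1\times\Mat_{N_2}$ given by $\tau_1$ is generically \'etale. It is injective on $\hat B$: the framed arc of $\cY$ determines the $K$-point of $M_1^\sharp$ by Lemma \ref{lem-chart}, and $\tau_1$ then determines the second frame. Up to a negligible set, $g_\infty\hat B$ consists of the pairs of a framed arc over $B$ and a basis of the lattice
\[
\{(\mathrm{Tr}(b_ia))_i\mid a\in\cA_2\}\subset\cO^{N_2}.
\]
By \eqref{eq-chain}, $\fj_{Z/M_1}(\omega_2)=\fj_g-N_2\ord\det\tau_1$.

Apply Proposition \ref{prop-scheme} and Lemma \ref{lem-lattice} below. They show that $B$ is measurable for $\cY$, and that a function $\Phi$ on $A\subset B$ is measurable for $\cY$ if and only if its pull-back to the preimage $\hat A\subset\hat B$ is measurable. The same holds for $\cX$ by symmetry. With $\Gamma=\{\GL_{N_1}\}\{\GL_{N_2}\}$, they also give
\begin{equation}\label{eq-two}
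\begin{aligned}
\Gamma\int_A\Phi\,d\mu_\cY&=\int_{\hat A}\Phi\,\LL^{-\fj_{Z/M_1}(\omega_2)}d\mu_Z,\\
\Gamma\int_A\Phi\,d\mu_\cX&=\int_{\hat A}\Phi\,\LL^{-\fj_{Z/M_2}(\omega_1)}d\mu_Z.
\end{aligned}
\end{equation}

\emph{Step 3: comparison of exponents.}
For $i=1,2$, the chain rule for $Z\to Q_i$ and for $V\to Q_i$ gives
\begin{align*}
\fj_{Z/M_i}(\omega_{3-i})+\fj_{M_i/Q_i}(\omega_i)&=\fj_{Z/Q}(\omega_1\wedge\omega_2)+\fj_{Q/Q_i},\\
\fj_{V/V_i}+\fj_{V_i/Q_i}&=\fj_{V/Q}+\fj_{Q/Q_i}.
\end{align*}
Subtract these and use Lemma \ref{lem-shift} below. We find that $\fj_{Z/M_i}(\omega_{3-i})-\fs_i-\fj_{V/V_i}$ is independent of $i$. Since $\fj_{V/V_1}=0$ and $\fj_{V/V_2}=\fj_f$, this means
\[
\fs_\cX-\fj_{Z/M_2}(\omega_1)=\fs_\cY-\fj_f-\fj_{Z/M_1}(\omega_2).
\]
The theorem now follows from \eqref{eq-two}.
\end{proof}

\subsubsection{Key lemmas}

\begin{lem}\label{lem-lattice}
Let $M$ be a variety and $A\subset J_\infty M$. For each $\gamma\in A$, let $\cL_\gamma\subset\cO^m$ be a lattice of finite colength $b(\gamma)$. Suppose that the set $A^{fr}\subset J_\infty(M\times\Mat_m)$ of pairs $(\gamma,\text{a basis of }\cL_\gamma)$ is measurable. Then $A$ and $b$ are measurable. A function $F$ on a subset $A'\subset A$ is measurable if and only if its pull-back to $A'^{fr}$ is, and then
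\[
\int_{A'^{fr}}F\,\LL^{mb}\,d\mu_{M\times\Mat_m}=\{\GL_m\}\int_{A'}F\,d\mu_M .
\]
\end{lem}

\begin{proof}
The pull-back of a measurable function to the measurable set $A^{fr}$ is measurable. Conversely, suppose that the pull-back of $F$ is measurable. Outside the arcs of a nowhere dense closed set $T$, the set $A'^{fr}$ is a countable union of stable cylinders on which $F$ and $b=\ord\det$ are constant. Their projections to $J_\infty M$ are stable cylinders. If $\gamma\in A'$ lies in none of them, then all bases of $\cL_\gamma$ lie in $T$. These bases are Zariski dense in $\Mat_m$ over $K$, so $T$ contains the whole fiber over the generic point of $\gamma$. Such arcs $\gamma$ form a negligible set. This proves the assertions on measurability.

Let $B$ be a stable cylinder contained in one of these projections. As $t^b\cO^m\subset\cL_\gamma$, any one basis modulo $t^{b+1}$ determines the lattice. So $\cL_\gamma/t^{n+1}\cO^m$ depends definably on $\pi_n\gamma$ for $n\gg0$, and $B^{fr}$ is stable.

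The Hermite normal form, with entries given by Teichm\"uller digits, provides a definable basis $x_0(\gamma)$. The other bases are $x_0u$ with $u\in\GL_m(\cO)$. Reducing $u$ modulo $t$ gives a definable surjection $\pi_nB^{fr}\to\pi_nB\times\GL_m(\kappa)$. Its fibers are cosets of $(t\cL_\gamma/t^{n+1}\cO^m)^m$, which has length $m(mn-b)$. Their successive truncations form towers of affine spaces. Lemma \ref{lem-affine} gives
\[
\pi_nB^{fr}\cong\pi_nB\times\GL_m(\kappa)\times\kappa^{m^2n-mb},
\]
and the formula follows.
\end{proof}

\begin{lem}\label{lem-shift}
On the framed twisted arcs of a chart, outside a negligible set,
\[
\fs_\cX=\fj_{V/Q}-\fj_{M/Q}(\omega).
\]
In particular $\fs_\cX$ is measurable.
\end{lem}

\begin{proof}
Let $\gamma\in J_\infty M$ be a framed twisted arc and put $B=\Gamma(V\times\Mat_N)'$. The map $B\to\cA$, $x_{g,i}\mapsto g(e_i)$, is a $G$-equivariant surjection. Let $\mathbf C$ be its conormal module and $C$ the component over $\cE$. We may compute $\fs_\cX$ from $C$, with $m=N^2$.

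The \'etale morphism $V\times\GL_N\to M^\circ$ identifies $T_\gamma\otimes K$ with $\Hom^G_\cA(\mathbf C,\cA)\otimes K$. We claim that it identifies the lattices:
\begin{equation}\label{eq-tangent}
T_\gamma=\Hom^G_\cA(\mathbf C,\cA)=\Hom^H_\cE(C,\cE).
\end{equation}
We may compute $T_\gamma$ on $M^+$, which agrees with $M$ near the generic point of $\gamma$. So $T_\gamma$ classifies square-zero extensions $\cO^\epsilon$ of $\cO$ by $\cO$ as $\Gamma(M^+)'$-algebras. The middle term of \eqref{eq-tangent} classifies equivariant square-zero extensions $\cA^\epsilon$ of $\cA$ by $\cA$ as $B$-algebras. The identification sends $\cO^\epsilon$ to the pull-back of the universal algebra.

Conversely, given $\cA^\epsilon$, put $\cO^\epsilon=(\cA^\epsilon)^G$. It surjects onto $\cO$, because $\bW[[t]]$ already does, and the kernel is $\cA^G=\cO$. By the five lemma, the images of the $x_{1,i}$ form a basis of $\cA^\epsilon$ over $\cO^\epsilon$. This gives an $\cO^\epsilon$-point of $M^+$. The two constructions are mutually inverse, which proves \eqref{eq-tangent}.

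Let $\alpha$ be the image of $\gamma$ in $Q$, let $\theta$ generate $\det\bar C_\alpha$, and put $dx=\bigwedge dx_{g,i}$. Let $o$ be the order of $\theta\wedge dx$ with respect to $\det\bar C$. By \eqref{eq-tangent}, the inclusion $\bar C\subset\bar C_\gamma\otimes\cE$ has determinant of order $v(C)$. Also $\det(g(e_i))^2$ is the discriminant of $\cA$, which has order $N\fd$. Hence
\[
\fj_{M/Q}(\omega)=o+v(C)-N^2\fd/2 .
\]

It remains to show that $o+\fd=\fj_{V/Q}$. Choose a uniformizer $s$ of $\cE$, and let $\beta$ be the resulting arc of $V\times\Mat_N$. As in Lemma \ref{lem-conormal}(3), $\cE=\cO\otimes_{\bW[[t]]}\bW[[s]]$, and $C_\beta$ is the conormal module of $B\otimes_{\bW[[t]]}\bW[[s]]\to\cE$. The cotangent complex of $\cE/\cO$ is $\Omega_{\cE/\cO}$ in degree zero. So the Jacobi-Zariski sequence reads
\[
0\to C\to C_\beta\to\Omega_{\cE/\cO}\to0 .
\]

Let $\hat R$ be the completion of $B/tB$ at the center of $\beta$. Then $C$ and $C_\beta$ are the conormal modules of $\cE$ in $\hat R[[t]]$ and in $\hat R[[s]]$. The conormal module in $\hat R[[s,t]]$ is isomorphic both to $C\oplus\cE$ and to $C_\beta\oplus\cE$. Thus $C$ and $C_\beta$ have torsion of the same length, and the inclusion $\bar C\subset\bar C_\beta$ has determinant of order $\fd$. Therefore $o+\fd$ is the order of $\theta\wedge dx$ with respect to $\det\bar C_\beta$. This is $\fj_{V\times\Mat_N/Q}(dx)=\fj_{V/Q}$.
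\end{proof}

\section{Birational geometry of Deligne-Mumford stacks}

\subsection{Divisors and invariants of pairs}

A regular DM stack $\cX$ is a local complete intersection over $P$. Its \emph{canonical sheaf} $\omega_\cX$ is the determinant of its cotangent complex over $P$. For a normal stack we extend this sheaf reflexively from the regular locus. A \emph{log DM stack} is a normal DM stack $\cX$ with a $\QQ$-divisor $D$ such that $\cL=\omega_\cX^{[m]}(mD)$ is invertible for some $m>0$.

Let $\gamma$ be a nondegenerate arc of a variety $X=\Spec R$, and let $\gamma_P$ be its image in $\Spec P$. The transitivity triangle for $P'\to R'\to K$ gives an isomorphism
\begin{equation}\label{eq-canonical}
\gamma^*\omega_X\otimes K\cong\det\bar C_\gamma\otimes(\det C_{\gamma_P})^{-1}\otimes K.
\end{equation}
It is compatible with morphisms which are \'etale at the generic point of $\gamma$, and with extensions of the disc. If $X$ is regular at the center, it holds over $\cO$.

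For a twisted arc of a log DM stack, apply \eqref{eq-canonical} to a branch. Let $\theta_\cX$ be a generator of the lattice on the right, and put
\[
\ff_D:=\tfrac1m\ord_\cL(\theta_\cX^{\otimes m}).
\]
If $\cX$ is regular, $\ff_D$ is the order of contact with $D$. In general, with the notation of the proof of Proposition \ref{prop-hensel}, it is locally the sum of the $c_i$ and of a multiple of the order of a rational function. So it is measurable.

\begin{defn}
For a constructible subset $W\subset|\cX_k|$, put
\[
\Sigma_W(\cX,D):=\int_{\pi^{-1}(W)}\LL^{\ff_D+\fs_\cX}d\mu_\cX .
\]
We omit $W$ when it is the whole special fiber.
\end{defn}

Let $f:\cY\to\cX$ and $f':\cY\to\cX'$ be birational. We write $f^*(K_\cX+D)=f'^*(K_{\cX'}+D')$ if, for some $m$, the natural isomorphism $f^*\cL\cong f'^*\cL'$ on a dense open substack extends to $\cY$.

\begin{thm}\label{thm-pairs}
Let $(\cX,D)$ and $(\cX',D')$ be log DM stacks, and let $f:\cY\to\cX$ and $f':\cY\to\cX'$ be proper birational morphisms. If $f^*(K_\cX+D)=f'^*(K_{\cX'}+D')$ and $f^{-1}(W)=f'^{-1}(W')$, then
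\[
\Sigma_W(\cX,D)=\Sigma_{W'}(\cX',D').
\]
\end{thm}

\begin{proof}
By definition of $\fj_f$, we have $\ff_D\circ f_\infty-\fj_f=\frac1m\ord_{f^*\cL}(\theta_\cY^{\otimes m})$. The right hand side is the same for $f$ and $f'$. Apply Theorem \ref{thm-main}.
\end{proof}

Properness was used only to know that $f_\infty$ and $f'_\infty$ are surjective outside negligible sets.

\subsection{Regular tame stacks}

A DM stack is \emph{tame} if the order of each stabilizer is invertible in the residue field.

\begin{defn}\label{def-orb}
Let $\cZ$ be a tame DM stack of finite type over $k$, possibly singular and nonreduced. Its \emph{cyclotomic inertia stack} parameterizes pairs $(x,a)$, where $x$ is an object and $a:\bmu_l\hookrightarrow\mathrm{Aut}(x)$ for some $l$. If $\bmu_l$ acts on the Zariski cotangent space at a geometric point $x$ with weights $1\le a_i\le l$, put $\sht(x,a)=\sum_i(1-a_i/l)$. This function is constructible, and we define
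\[
\{\cZ\}_{orb}:=\sum_{q\in\QQ}\{\sht^{-1}(q)\}\LL^q .
\]
\end{defn}

For smooth $\cZ$ this is the invariant $\sum_\cV\{\cV\}\LL^{\sht(\cV)}$ of \cite{Y06}.

\begin{prop}\label{prop-tame}
If $\cX$ is regular and tame, then $\Sigma(\cX,0)=\{\cX_k\}_{orb}$.
\end{prop}

\begin{proof}
We work in one chart. For $x\in\Theta$, let $\fm_x$ be the corresponding maximal ideal of the regular ring $\Gamma(V)'/t$. The $d$-dimensional space $\fm_x/\fm_x^2$ surjects onto the cotangent space of the special fiber, and the stabilizer acts trivially on the kernel. So we may compute $\sht$ from the weights on $\fm_x/\fm_x^2$.

Fix $l$ and weights $a_1,\dots,a_d$. Let $I$ be the definable set of pairs $(x,a)$ with these weights, and put $\cV=[I/G]$ and $w=\sharp\{i\mid a_i<l\}$. For a twisted arc with $\sharp H=l$, we have $\cE=\cO[t^{1/l}]$, and the action on $t^{1/l}$ identifies $H$ with $\bmu_l$. Let $A$ be the set of twisted arcs giving pairs in $I$.

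The set $\tilde A\subset J_\infty M$ is a stable cylinder. Indeed, a normal algebra is generically a torsor if $G$ permutes its local factors transitively and $H$ acts faithfully on the cotangent line of $\cE$. These are conditions on the $1$-jet, and $M^\circ$ is regular.

Let $n\gg0$. A \emph{marking} of a jet in $\pi_n\tilde A$ is a local factor $\cE/t^{n+1}$ with an element $s$ of weight one such that $s^l=t$. Let $Y_n$ be the definable set of marked jets. The group $G$ acts freely on the markings. If $l=1$, then $Y_n/G=\pi_n\tilde A$. If $l>1$, then $s$ is unique up to multiplication by $\bmu_l\times(1+t^n\cO_n)$, so $Y_n/G\to\pi_n\tilde A$ has affine lines as fibers.

A marked jet is given by a pair $(x,a)\in I$, an equivariant $(ln+l-1)$-jet of $V$ at $x$ in the parameter $s$, and a frame of the induced algebra. Choose regular parameters $u_i$ at $x$ of weights $a_i$. Equivariance means that the $j$-th digit of $u_i$ vanishes unless $j\equiv a_i\bmod l$. This leaves $nd+w$ free digits, and all such jets extend to equivariant arcs.

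Let $I^{fr}\to I$ be the bundle of frames of the algebra induced from $\kappa[s]/s^l$. The group $G$ acts freely on $I^{fr}$, and $I^{fr}/G$ is a $\GL_N$-torsor over $\cV$. First add the digits level by level, and then lift the frame level by level. This exhibits $Y_n\to I^{fr}$ as a tower of affine spaces of total dimension $nd+w+nN^2$. The affine structures are $G$-equivariant, since $\delta$ is intrinsic. Lemma \ref{lem-affine} gives
\[
\{Y_n/G\}=\{\cV\}\{\GL_N\}\LL^{nd+w+nN^2}.
\]
Hence $\mu_\cX(A)=\{\cV\}$ if $l=1$, and $\mu_\cX(A)=\{\cV\}\LL^{w-1}$ if $l>1$.

We compute $\fs_\cX$ for $l>1$. We have $\fd=(l-1)/l$. The module $C$ is free with a basis of eigenvectors, and a basis vector of weight $j\in[0,l)$ contributes $j/l$ to $v(C)$. The weights of $C/sC$ are those of the cotangent space of $\Gamma(V)'[x_1,\dots,x_m]$, with the weight one of $s$ removed. Therefore
\[
v(C)=\sum_{a_i<l}\frac{a_i}l+\frac{m\fd}2-\frac1l,\qquad \fs_\cX=1-\sum_{a_i<l}\frac{a_i}l .
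\]
In all cases $\mu_\cX(A)\LL^{\fs_\cX}=\{\cV\}\LL^{\sht}$. Summing over $l$, the weights and the charts proves the proposition.
\end{proof}

\subsection{$K$-equivalence over a regular base}

Let $S$ be a regular Noetherian scheme. Regular DM stacks $\cX,\cX'$ of finite type over $S$ are \emph{$K$-equivalent} if there are a reduced DM stack $\cY$ and proper birational $S$-morphisms $f:\cY\to\cX$, $f':\cY\to\cX'$ such that the generic isomorphism $f^*\omega_{\cX/S}\cong f'^*\omega_{\cX'/S}$ extends to $\cY$. The stack $\cY$ may be singular and wild.

Passing to a perfect residue field can destroy regularity. We avoid this by raising the dimension of the base.

\begin{lem}\label{lem-perfect}
Let $\Lambda_0$ be a Noetherian local ring with residue field $k_0$, and let $X$ be a regular scheme of finite type over $\Lambda_0$. There is a flat local homomorphism to a complete Noetherian local ring $\Lambda$, with residue field the perfect closure $k$ of $k_0$, such that $X_\Lambda$ is regular along its special fiber.
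\end{lem}

\begin{proof}
Completion preserves regularity along the special fiber. So we may assume that $\Lambda_0$ is complete and $k_0$ is imperfect. By Cohen's structure theorem it suffices to treat $\Lambda_0=O[[z]]$, where $O$ is a Cohen ring of $k_0$.

Let the elements $b_i\in O$ lift a $p$-basis $(\bar b_i)$ of $k_0$. For a finite set $E$ of indices, there is a homomorphism $O\to\bW(k)[[w_i\mid i\in E]]$ lifting $k_0\subset k$, with $b_i\mapsto[\bar b_i]+w_i$ for $i\in E$ and $b_i\mapsto[\bar b_i]$ otherwise. The induced map $\Lambda_0\to\Lambda_E:=\bW(k)[[w,z]]$ is flat, because $(p,z)$ maps to a regular sequence. The special fiber of $X_{\Lambda_E}$ is independent of $E$.

Near a point $y$ of its special fiber, $X$ is cut out in some $\Spec\Lambda_0[x_1,\dots,x_b]$ by part of a regular system of parameters. The scheme $X_{\Lambda_E}$ is regular at the corresponding point if and only if these equations remain independent in the cotangent space. This condition is open on the special fiber, and it persists when $E$ is enlarged. By quasi-compactness it suffices to find, for each $y$, a set $E$ for which the map of cotangent spaces of the ambient schemes is injective after extension of scalars.

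Dividing by $(p,z)$, we are reduced to the map $k_0[x]\to k[[w]][x]$. The cotangent space at $y$ injects into $\Omega_{k_0[x]/\mathbb F_p}\otimes k_0(y)$. Its image lies in the span of the $dx_j$ and of finitely many $db_i$. Let $E$ contain these indices. The derivations $\partial/\partial x_j$ and $\partial/\partial w_i$ restrict to the linear forms dual to $dx_j$ and $db_i$. This proves the injectivity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-K}]
Apply Lemma \ref{lem-perfect} over $\Lambda_0=\cO_{S,s}$ to the disjoint union of $\Spec\Lambda_0$ and atlases of $\cX$ and $\cX'$. Then $\Lambda$ is regular. Flat base change preserves properness and birationality.

Replace $\cX_\Lambda$ and $\cX'_\Lambda$ by the unions of those components of their regular loci which meet the special fiber. Replace $\cY_\Lambda$ by the reduced intersection of the two preimages. This removes no twisted arc, so $f_\infty$ and $f'_\infty$ remain bijective outside negligible sets. The canonical sheaves of the new stacks are the pull-backs of $\omega_{\cX/S}$ and $\omega_{\cX'/S}$, both tensored with $\omega_{\Lambda/P}$. Now apply Theorem \ref{thm-pairs} and Proposition \ref{prop-tame} to each pair of corresponding components.
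\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-zeta}]
Let $k$ be a finite field. Compactly supported \'etale cohomology maps $\hM_k$ to the completion by weights of the Grothendieck ring of mixed Galois representations, and the uncompleted ring injects into this completion \cite[\S3.3]{Y06}. So the fibers at each prime have the same zeta function by Theorem \ref{thm-K}.

For the second assertion, let $Y$ be the normalized graph of the birational map $X\dashrightarrow X'$. Since $X$ and $X'$ are regular, $K_{Y/X}$ and $K_{Y/X'}$ are effective, and they are exceptional over $X$ and $X'$ respectively. The Cartier divisor
\[
K_{Y/X'}-K_{Y/X}=f^*K_X-f'^*K_{X'}
\]
is anti-nef over $X$ and has effective push-forward to $X$. The negativity lemma, which holds for projective birational morphisms of normal excellent schemes \cite[\S2]{BMP}, says that such a divisor is effective. By symmetry it is zero, so $X$ and $X'$ are $K$-equivalent.
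\end{proof}

\subsection{Wild McKay correspondence and log canonical thresholds}

In Corollary \ref{cor-mckay}, let $\Lambda^n$ denote the module of linear forms on $V=\AA^n_\Lambda$. The function $v$ on twisted arcs of $\cB$ is $v(\Lambda^n\otimes\cE)$.

\begin{proof}[Proof of Corollary \ref{cor-mckay}]
Put $\cX=[V/G]$ and $Q=V/G$. The morphism $\cX\to Q$ is proper and birational, and it is an isomorphism in codimension one. By Theorem \ref{thm-pairs}, $\Sigma(Q,0)=\int\LL^{\fs_\cX}d\mu_\cX$.

Let $M$ and $M_0$ be the frame varieties of $\cX$ and $\cB$. Over $M_0^\circ$, the variety $M\subset M_0\times\AA^{nN}$ is a subbundle of rank $n$. The framed arcs of $\cX$ above a framed arc of $\cB$ form the saturated lattice $\Xi=\Hom^G(\Lambda^n,\cA)\subset\cO^{nN}$. Some $n$ of the coordinates give an isomorphism $\tau:\Xi\to\cO^n$. Comparing the orders of the Pl\"ucker coordinates, we divide the framed arcs of $\cB$ into finitely many measurable sets, on each of which one $\tau$ works.

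Over such a set, the birational morphism $g:M\to M_0\times\AA^n$ given by $\tau$ is bijective on arcs. Put $\eta=d\tau_1\wedge\dots\wedge d\tau_n$. It generates $\det\Xi^\vee$, so $\fj_{V/\Lambda}(\eta)=-v$. The chain rule gives
\begin{align*}
\fj_{M/Q}(\omega)+\fj_{Q/\Lambda}(\eta)&=\fj_g+\fj_{M_0/\Lambda}(\omega),\\
\fj_{V/Q}+\fj_{Q/\Lambda}(\eta)&=-v .
\end{align*}
By Lemma \ref{lem-shift}, $\fs_\cX=\fs_\cB-v-\fj_g$. Proposition \ref{prop-scheme} now yields the formula, the arcs of $\AA^n$ contributing the factor $\LL^n$.
\end{proof}

In Corollary \ref{cor-lct}, put $X=\Spec\Lambda$. By definition $\lct(\fa)=\inf_E(1+k_E)/\ord_E\fa$. Here $E$ runs over the prime divisors above the closed point on normal birational models $Y$ of $X$, and $k_E$ is the length of $\Omega_{Y/X}$ at the generic point of $E$. The proof follows the valuative method of \cite{ELM}.

\begin{proof}[Proof of Corollary \ref{cor-lct}]
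Let $A_n$ be the cylinder of arcs along which $\fa$ has order at least $n+1$. We must show that $\lct(\fa)=\inf_n(d-\dim A_n)/(n+1)$.

Given $E$, shrink $Y$ around its generic point. We may assume that $Y$ and $E$ are regular, that $E$ is the reduced special fiber, and that $\fa\cO_Y$ and the Jacobian ideal are powers of the ideal of $E$. The arcs of $Y$ with contact order $q\ge1$ along $E$ form a cylinder of dimension $d-q$. By Proposition \ref{prop-scheme}, its image $B_{E,q}$ in $J_\infty X$ is a cylinder of dimension $d-q(1+k_E)$. We have $B_{E,1}\subset A_n$ for $n+1=\ord_E\fa$. Hence the infimum is at most $\lct(\fa)$.

For the converse, let $\dim\gamma$ be the infimum of the dimensions of the stable cylinders containing an arc $\gamma$. By compactness there is $\gamma\in A_n$ with $\dim\gamma=\dim A_n$. By Lemma \ref{lem-negligible}, no nonzero function vanishes on $\gamma$. So $\gamma$ defines a valuation of the function field of $X$.

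Blow up its center repeatedly. Quadratic transforms of regular local rings are regular, so after shrinking we obtain regular varieties $Y_i$ and lifts $\gamma_i$ of $\gamma$. By Proposition \ref{prop-scheme}, $\dim\gamma_i=\dim\gamma+\fj_{Y_i/X}(\gamma_i)$. This integer is at most $d$. It increases whenever the center has codimension at least two, because the next blow-up then has nonzero relative differentials at the new center. So at some stage the center is a divisor $E$. Then $\gamma\in B_{E,q}$ for some $q$, and
\[
d-\dim A_n\ge q(1+k_E),\qquad n+1\le q\ord_E\fa .
\]
This gives the opposite inequality.
\end{proof}

\end{document}
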